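\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lp}[1]{{}^{\perp}#1}
\newcommand{\hP}{\widehat{P}}

\begin{document}

\title[K$(\pi,1)$'s for Elliptic Artin Groups]
{K$(\pi,1)$'s for Elliptic Artin Groups of Type $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

To an element $\gamma$ of a finite reflection group $W$, Brady and Watt \cite{BW1} attach a complex $K(W,\gamma)$ built from the interval $[I,\gamma]$ for reflection length. Extending \cite{Br}, they show that it is aspherical when the interval is a lattice. For a Coxeter element of type $C_n$ or $D_n$ they verify this condition and identify the fundamental group with the Artin group. Here we take the construction beyond Coxeter groups, to elliptic Weyl groups, where the lattice condition fails.

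Much is now known for Coxeter groups. The theorem of \cite{BW1} holds in all finite types \cite{Be1,BW2}, in all affine types \cite{MS,PS} and in rank three \cite{DPS}. O'Brien \cite{OB} identifies the group in XL type, and a proof of the K$(\pi,1)$ conjecture for all Coxeter groups of finite rank is given in \cite{Op}. There is also a recent preprint \cite{Top} on dual structures for Artin groups, which we have not been able to consult.

Van der Lek \cite{vdL} conjectured that the regular orbit spaces of the double affine Weyl groups are aspherical too. Their fundamental groups are the double affine, or elliptic, Artin groups. As Ion and Roller explain in \cite{IR}, this conjecture is not covered by \cite{Op}. They prove it in types $A$ and $C$. In types $E_6$, $E_7$ and $E_8$ the spaces are the discriminant complements of the three simple elliptic hypersurface singularities. Their asphericity, which is also a question of K.~Saito, has been known only conditionally, on a CAT(0) conjecture of Allcock \cite{All}; see \cite[\S 1.5]{IR}.

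We settle these three cases. Let $\X$ be a weighted projective line of tubular type and let $P$ be the poset of subcategories of its derived category which are generated by exceptional sequences. By \cite{BaW} this is the interval below a Coxeter element in the hyperbolic cover of the elliptic Weyl group of type $D_4$, $E_6$, $E_7$ or $E_8$; see also \cite{BBNS}. We prove that \emph{the Brady--Watt complex $K(P)$ is aspherical} (Theorem~\ref{aspherical}), and that \emph{in types $E_6$, $E_7$ and $E_8$ it is a K$(\pi,1)$ for the elliptic Artin group, homotopy equivalent to van der Lek's space} (Theorem~\ref{main}). Hence van der Lek's conjecture holds in these types, and the discriminant complement of every simple elliptic hypersurface singularity is aspherical. We do not reach the conjecture in the remaining types. In particular, in type $D_4$ we do not identify $K(P)$ with the orbit space.

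Several ideas come from earlier work. McCammond and Sulway \cite{MS} completed the affine intervals to lattices by gluing in a product of lattices of type $C$, and Hanson and Reading \cite{HaR} describe that completion by means of tubes. Paolini and Salvetti \cite{PS} deduced asphericity of the affine complex from asphericity of the completed one. We glue in one such product for every rational slope, and show that this suffices. Comparing an interval complex with a discriminant complement through the Lyashko--Looijenga map is the method of Bessis \cite{Be2}. The facts about that map which we need are due to Jaworski \cite{Ja} and to Hertling and Roucairol \cite{HR}.

Section 2 defines $P$ and section 3 studies the part of it which belongs to one slope. The lattice is constructed in section 4, and asphericity is proved in section 5. Section 6 identifies the homotopy type and the group.

\section{A partial order on exceptional subcategories.}

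We use the following abstraction of an interval $[I,\gamma]$.

\begin{definition}
A \emph{germ} is a set $Q$ with elements $1$, $\gamma$ and a partially defined product such that
\begin{enumerate}
\item $1x=x1=x$, and if one of $(xy)z$, $x(yz)$ is defined then so is the other and they are equal;
\item each of $xy=xz$ and $yx=zx$ implies $y=z$;
\item for each $x$ there are \emph{complements} $\partial x$ and $x'$ with $x\,\partial x=x'x=\gamma$;
\item there is a length $l:Q\to\Z$ with $l(xy)=l(x)+l(y)$ and $l(x)>0$ for $x\ne1$.
\end{enumerate}
We write $x\le z$ if $z=xy$ for some $y$.
\end{definition}

This is a partial order of finite height, with least element $1$ and greatest element $\gamma$. So it is a lattice as soon as any two elements have a meet. The product $xy$ is defined if and only if $y\le\partial x$.

Let $\X$ be a complex weighted projective line whose weights $(p_1,\dots,p_r)$ are
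\[(2,2,2,2),\quad (3,3,3),\quad (2,4,4)\quad\mbox{or}\quad(2,3,6),\]
and let $\DD$ be its bounded derived category of coherent sheaves. \emph{Subcategory} will always mean thick subcategory, and objects are considered up to shift. We put
\[x^\perp=\{Y:\Hom^*(x,Y)=0\},\qquad \lp{x}=\{Y:\Hom^*(Y,x)=0\}.\]
When $\Hom^*(y,x)=0$, we define the product $xy$ to be the subcategory generated by $x$ and $y$. This product is associative. If $z=xy$ then $x=z\cap y^\perp$ and $y=z\cap\lp x$. We call $x\subseteq z$ \emph{admissible} in $z$ if
\[z=(z\cap x^\perp)\,x=x\,(z\cap\lp x).\]
It is then admissible in every subcategory between $x$ and $z$.

An object $E$ is \emph{exceptional} if $\Hom^*(E,E)=\C$. A sequence $(E_1,\dots,E_k)$ of such objects is exceptional if $\Hom^*(E_j,E_i)=0$ for $j>i$, and is \emph{full} if it generates $\DD$. A subcategory generated by an exceptional sequence is admissible in $\DD$. We need the following facts from \cite{GL,LM,Me1,Me2}.

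\begin{itemize}
\item[(X1)] The category of sheaves is hereditary, and $\DD$ has a Serre functor $\tau[1]$. There is a full exceptional sequence, and $K_0(\DD)$ has rank $n=2+\sum(p_i-1)$. We denote the Euler form by $\chi$.
\item[(X2)] Each indecomposable sheaf has a slope $q\in\Q\cup\{\infty\}$. The sums of those of slope $q$ form an exact abelian category closed under extensions, which is a direct sum of mutually orthogonal tubes. Of these, $r$ have ranks $p_1,\dots,p_r$ and the rest have rank one. A tube of rank $p$ is equivalent to the category of nilpotent representations of an oriented $p$-cycle, with $\tau$ acting as the rotation.
\item[(X3)] Let $B$ and $Y$ be indecomposable sheaves, and suppose the class of $B$ is fixed by $\tau$. Then $\chi(B,Y)=0$ if and only if $B$ and $Y$ have the same slope. (This is the Riemann--Roch formula.)
\item[(X4)] An exceptional sheaf is determined by its class. The braid group acts transitively, by mutation, on the full exceptional sequences. If $E$ is exceptional then $E^\perp$ is the bounded derived category of a finite-dimensional hereditary algebra.
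\end{itemize}

\begin{definition}
Let $P$ be the set of subcategories of $\DD$ generated by exceptional sequences, including $1=0$ and $\gamma=\DD$. For $x\in P$ put $l(x)=\rk K_0(x)$.
\end{definition}

Combine (X4) with Crawley-Boevey's theorem on exceptional sequences for hereditary algebras \cite{CB}. It follows that if $x\subseteq z$ lie in $P$ then so do $z\cap x^\perp$ and $z\cap\lp x$, and that the exceptional sequences generating a given $z\in P$ form one orbit under mutation. Thus $P$ is a germ, its order is inclusion, and $\partial x=\lp x$. Serre duality gives $x^\perp=\tau(\lp x)$.

An indecomposable object of length $m$ in a tube of rank $p$ is exceptional if $m<p$, and has a nonzero nilpotent endomorphism if $m>p$. If $m=p$ we call it a \emph{loop}. The class of a loop is nonzero and is fixed by $\tau$. We write $T_{q,1},\dots,T_{q,r}$ for the subcategories generated by the tubes of slope $q$ and rank greater than one, and $T_q$ for their sum. Every exceptional sheaf of slope $q$ lies in $T_q$.

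\begin{lemma}\label{loops}
\begin{itemize}
\item[(a)] A subcategory which contains no loop belongs to $P$.
\item[(b)] If $x\in P$ and $x\subseteq T_q$ then $x$ contains no loop.
\item[(c)] If $B$ is a loop of slope $q$ then every indecomposable object of $B^\perp$ has slope $q$. In particular, if $B\in x\in P$ then $x^\perp\subseteq T_q$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The cone of a map of sheaves is the sum of its cokernel and its shifted kernel. So a subcategory is closed under kernels. In a nonzero subcategory, an indecomposable sheaf of least length in its tube therefore has no nonzero nilpotent endomorphism, and is exceptional or a loop. Now suppose $w$ contains no loop, and let $x$ be generated by a longest exceptional sequence in $w$. Then $w\cap x^\perp$ contains neither an exceptional object nor a loop, so it is zero and $w=x$.

(b) The form $\chi$ is unimodular on $K_0(x)\subseteq K_0(\DD)$. By (X3) the class of a loop in $x$ would lie in its radical.

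(c) This follows from (X3), since $x^\perp$ is generated by exceptional sheaves.
\end{proof}

\section{The tubes of a fixed slope.}

Call a subcategory of $T_{q,i}$ \emph{large} if it contains a loop and \emph{small} otherwise. By Lemma~\ref{loops}, the small ones are exactly those which belong to $P$.

\begin{lemma}\label{tube}
The category $T=T_{q,i}$ has finitely many subcategories, and all are admissible in $T$. If a product $xy$ of subcategories of $T$ is defined, then at most one of $x,y$ is large, and $xy$ is large if and only if one of them is.
\end{lemma}

\begin{proof}
Small subcategories are admissible since they lie in $P$. Suppose $x$ contains a loop $B$. Let $S_1,\dots,S_p$ be the composition factors of $B$ from top to socle, so that $\tau S_j=S_{j+1}$ with indices modulo $p$. Let $b$, $e$ and $e'$ be generated by $B$, by $S_2,\dots,S_p$ and by $S_1,\dots,S_{p-1}$ respectively. The top of $B$ and the socle of $\tau B$ are both $S_1$, so Serre duality gives $\Hom^*(B,e)=0$. Similarly $\Hom^*(e',B)=0$. Hence $T=eb=be'$, with $e$ and $e'$ small.

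Since $b\subseteq x$ we get $x=(x\cap e)\,b$. The subcategory $x\cap e$ is small, so $e=y\,(x\cap e)$ for some $y$, and then $T=yx$. Using $e'$ we get $T=xy'$ in the same way. Thus $x$ is admissible. We have also shown that every subcategory of $T$ is generated by exceptional objects and loops, of which $T$ has finitely many.

Any two loops $B,B'$ in $T$ have $\Hom(B,B')\neq0$, because the top of $B$ occurs in $B'$. So two large subcategories have no product. A product of small subcategories lies in $P$ and so is small.
\end{proof}

Let $F_{q,i}$ be the set of subcategories of $T_{q,i}$, and let
\[F_q=F_{q,1}\times\dots\times F_{q,r}\]
be the set of subcategories of $T_q$. By Lemma~\ref{tube}, $F_q$ is a finite germ with greatest element $T_q$. It is a lattice, the meet being intersection. In fact $F_{q,i}$ is the lattice of type $C_{p_i}$ studied in \cite{BW1} (see \cite{Kr}), though we will not need this.

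\begin{definition}
An element of $F_q$ is \emph{mixed} if some but not all of its $r$ components are large. An element $x\in P$ is \emph{$q$-horizontal} if $x\subseteq T_q$ and \emph{$q$-vertical} if $x^\perp\subseteq T_q$. Let $D_q$ be the set of elements of $P$ of these two kinds.
\end{definition}

Since $\tau T_q=T_q$, an element $x$ is $q$-vertical if and only if $\lp x\subseteq T_q$. Both complement maps of $P$ interchange the two kinds.

\begin{proposition}\label{rho}
The map $\rho(x)=x\cap T_q$ is a bijection from $D_q$ to the set of unmixed elements of $F_q$. For $x,y\in D_q$, the product $xy$ is defined if and only if $\rho(x)\rho(y)$ is. In that case $xy\in D_q$ and $\rho(xy)=\rho(x)\rho(y)$.
\end{proposition}

\begin{proof}
The horizontal elements are the elements of $F_q$ with all components small, and $\rho$ fixes them. If $x$ is vertical, then $x=\lp{(x^\perp)}=(\lp x)^\perp$ gives
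\[x^\perp\,\rho(x)=T_q=\rho(x)\,\lp x .\]
So $\rho$ commutes with both complement maps. By Lemma~\ref{tube} it takes the vertical elements bijectively to the elements with all components large.

Next, $x\subseteq y$ if and only if $\rho(x)\subseteq\rho(y)$. This is clear if $x$ is horizontal. It follows by taking complements if both are vertical. If $x$ is vertical and $y$ is horizontal, both inclusions are false. Hence $y\le\partial x$ if and only if $\rho(y)\le\partial\rho(x)$, which is the claim about definedness.

Two vertical elements have no product, and for two horizontal elements there is nothing more to prove. If $x$ is vertical and $y$ is horizontal then
\[\lp{(xy)}=\lp x\cap\lp y=T_q\cap\lp{\rho(x)}\cap\lp y=\partial(\rho(x)y).\]
So $xy$ is vertical and $\rho(xy)=\rho(x)y$. The remaining case is symmetric.
\end{proof}

\section{The lattice property.}

\begin{example}
The poset $P$ is not a lattice. Let $E$ be a simple object in the first tube of slope $q$, and let $E'$ be the indecomposable object of length $p_1-1$ composed of the other simple objects. Both are exceptional, and they generate a large subcategory $w$. By Lemma~\ref{loops}(c) every upper bound for $E$ and $E'$ in $P$ is $q$-vertical. The minimal ones correspond under $\rho$ to the elements $(w,b_2,\dots,b_r)$, where $b_i$ is generated by any one of the $p_i$ loops of $T_{q,i}$.
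\end{example}

\begin{definition}
Let $\hP$ be obtained by gluing $F_q$ to $P$ along $D_q$, by means of $\rho$, for every $q\in\Q\cup\{\infty\}$. We declare $xy=z$ in $\hP$ if this equation holds in $P$ or in some $F_q$.
\end{definition}

Thus $\hP$ consists of $P$ and the mixed elements of all slopes. We regard its elements as subcategories of $\DD$, and each $F_q$ as a subset of $\hP$. The product is well defined, by Proposition~\ref{rho} and because a mixed element determines its slope.

\begin{lemma}\label{germ}
The set $\hP$ is a germ, and its order is inclusion of subcategories.
\end{lemma}

\begin{proof}
Suppose $w=xy$ and $wz$ are defined. We claim that both products take place in $P$ or both take place in one $F_q$. If $x$ and $y$ lie in $P$, then either $z\in P$, or $z$ is mixed of some slope $q$. In the latter case $w$ is $q$-horizontal, and hence so are $x$ and $y$. Now let $x$ or $y$ be mixed of slope $q$. Then $w$ is mixed of slope $q$ or is $q$-vertical. If $w$ is mixed, the claim is clear. If $w$ is vertical it contains a loop, so it is not horizontal for any slope and has no product with a mixed element. Hence $z\in P$ and $z\subseteq\lp w\subseteq T_q$. This proves the claim. Together with its mirror image it gives associativity.

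By Lemma~\ref{tube}, if two terms of an equation $xy=z$ in $F_q$ are unmixed then so is the third. So cancellation in $\hP$ reduces to cancellation in $P$ and the $F_q$. Complements exist in each piece. For a length, take $r\,l$ on $P$, and on a subcategory $x$ of $T_q$ with $k$ large components take
\[r\rk K_0(x)-(r-2)k .\]
This is positive for $x\neq1$ and additive on $F_q$. The two definitions agree on $D_q$, since they agree on horizontal elements and $n=\sum p_i-(r-2)$.

It remains to compare a mixed element $x$ of slope $q$ with an element $y\in P$. If $x\subseteq y$ then $y$ is $q$-vertical by Lemma~\ref{loops}(c), and $x\subseteq\rho(y)$, so $x\le y$. If $y\subseteq x$ then $y$ is $q$-horizontal, so $y\le x$. Conversely, $x\le y$ means that $y\in D_q$ and $x\subseteq\rho(y)\subseteq y$. Likewise $y\le x$ means that $y\in D_q$ and $\rho(y)\subseteq x$, which forces $y$ to be horizontal.
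\end{proof}

\begin{thm}\label{lattice}
The germ $\hP$ is a lattice. The meet in $\hP$ of two elements of $F_q$ is their meet in $F_q$.
\end{thm}

\begin{proof}
Let $x,y\in\hP$ and $w=x\cap y$. By Lemma~\ref{germ} we must find a largest element of $\hP$ contained in $w$.

Suppose first that $x$ or $y$ is contained in some $T_q$. That element has a small component, so $w$ is a subcategory of $T_q$ with a small component. It is therefore mixed or horizontal, and it is the meet.

Otherwise $x,y\in P$. If $w$ contains no loop then $w\in P$ by Lemma~\ref{loops}(a), and it is the meet. If $w$ contains a loop of slope $q$, then $x$ and $y$ are $q$-vertical by Lemma~\ref{loops}(c).

So let $x$ and $y$ be any two $q$-vertical elements. We have $w=v^\perp$, where $v\subseteq T_q$ is generated by $\lp x$ and $\lp y$. If $v$ contains no loop then $v\in P$, so $w$ is $q$-vertical and is the meet. If $v$ contains a loop, every indecomposable object of $w$ has slope $q$. Hence every element of $\hP$ contained in $w$ is contained in $w\cap T_q$. The latter is a complement of $v$ in $F_q$, so it has a small component and belongs to $\hP$. It is therefore the meet.

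When $x$ and $y$ lie in $F_q$, either one of them is contained in $T_q$ or both are $q$-vertical. In each of these cases the meet we found corresponds to $x\cap y\cap T_q$, which is the meet in $F_q$.
\end{proof}

\section{Poset groups and K$(\pi,1)$'s.}

\begin{definition}
For a germ $Q$, let $K(Q)$ be the complex with a $d$-simplex $[x_1|\dots|x_d]$ for each sequence of elements $x_i\ne1$ whose product is defined. Faces are obtained by deleting $x_1$, deleting $x_d$, or multiplying two neighbours. The \emph{poset group} $\Gamma(Q)=\pi_1K(Q)$ has a generator $\{x\}$ for each $x\neq1$, with relations $\{x\}\{y\}=\{xy\}$. Let $\Gamma_+(Q)$ be the monoid with this presentation.
\end{definition}

For $Q=[I,\gamma]$ these are the complex and the group of \cite{BW1}.

Suppose that $Q$ is a lattice. Then it is a Garside germ, and the following facts hold whether or not $Q$ is finite \cite[Chapters V and VI]{DDGKM}. The monoid $\Gamma_+$ is cancellative, contains $Q$ and embeds in $\Gamma$. We have $\Gamma=\bigcup_k\{\gamma\}^{-k}\Gamma_+$. Each element of $\Gamma_+$ has a greatest right divisor in $Q$, and has a unique \emph{normal form} $\{x_1\}\cdots\{x_k\}$ with $x_i\neq1$ and $\partial x_i\wedge x_{i+1}=1$. The next proposition is standard \cite{Br,BW1,CMW}, and we recall the argument.

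\begin{proposition}\label{garside}
If the germ $Q$ is a lattice then $K(Q)$ is aspherical.
\end{proposition}

\begin{proof}
The universal cover is a simplicial complex with vertex set $\Gamma$. It is an increasing union of translates of the full subcomplex on $\Gamma_+$. Build this subcomplex by adding vertices in order of length. A vertex $g\neq1$ is attached along the order complex of the nontrivial right divisors of $g$ in $Q$, and this is a cone. So the subcomplex is contractible.
\end{proof}

We will use a second description of $K(Q)$, valid for any germ. Give the simplex $[x_1|\dots|x_d]$ the coordinates $0\le\theta_1\le\dots\le\theta_d\le1$. An interior point determines a function $f:(0,1)\to Q$, with $f(\theta_i)=x_i$ and $f=1$ elsewhere. This extends uniquely to a function $f:\R\to Q$ with discrete support such that
\begin{equation}\label{window}
\prod_{\theta\in[s,s+1)}f(\theta)=\gamma\qquad\mbox{for all }s\in\R,
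\end{equation}
the product being taken in increasing order. Indeed $f(0)$ is a complement of $x_1\cdots x_d$, and $f(\theta+1)=\partial^2f(\theta)$. The axioms show that $\partial^2$ is an automorphism of $Q$. In this way the points of $K(Q)$ are identified with the functions satisfying (\ref{window}). The face identifications say that values are multiplied when points of the support collide. Translation of functions gives an action of $\R$ on $K(Q)$. It is continuous, being piecewise linear on each simplex.

Let $K(D_q)=K(P)\cap K(F_q)$. This is the subcomplex whose simplices have all their entries in $D_q$.

\begin{lemma}\label{cover}
The complexes $K(D_q)$ and $K(F_q)$ are aspherical, and the maps
\[\pi_1K(D_q)\to\Gamma(F_q)\to\Gamma(\hP)\]
are injective.
\end{lemma}

\begin{proof}
Proposition~\ref{garside} applies to $F_q$. The inclusion $F_q\subset\hP$ preserves $\gamma$, complements and, by Theorem~\ref{lattice}, meets. So it preserves normal forms, and the second map is injective.

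The description by functions shows that $K(F_q)=\prod_iK(F_{q,i})$, so $\R^r$ acts on $K(F_q)$. By Lemma~\ref{tube}, a function $f_i\in K(F_{q,i})$ takes a large value at exactly one point of $\R/\Z$. These points define a continuous $\R^r$-equivariant map
\[z:K(F_q)\to(\R/\Z)^r .\]
A function has no mixed value precisely when the $r$ points coincide. So $K(D_q)$ is the preimage of the diagonal circle. Consider the map
\[K(D_q)\times\R^{r-1}\to K(F_q),\qquad (f,s)\mapsto(0,s)\cdot f .\]
By equivariance it is the pullback along $z$ of the covering
\[(\R/\Z)\times\R^{r-1}\to(\R/\Z)^r,\qquad(\theta,s)\mapsto(\theta,\dots,\theta)+(0,s).\]
So it is a covering map. As $K(D_q)$ is connected, the remaining claims follow.
\end{proof}

\begin{thm}\label{aspherical}
For every tubular weighted projective line, the complex $K(P)$ is aspherical and $\Gamma(P)$ embeds in $\Gamma(\hP)$.
\end{thm}

\begin{proof}
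A simplex of $K(\hP)$ with a mixed entry lies in exactly one $K(F_q)$. So $K(\hP)$ is obtained from $K(P)$ by attaching each $K(F_q)$ along $K(D_q)$. By Lemma~\ref{cover} the group $\pi_1K(D_q)$ injects into $\Gamma(F_q)$. It also injects into $\Gamma(P)$, because it injects into $\Gamma(\hP)$. Thus $\Gamma(\hP)$ is the fundamental group of a star-shaped graph of groups with central vertex group $\Gamma(P)$, and $\Gamma(P)$ embeds in it.

The universal cover $U$ of $K(\hP)$ is contractible, by Theorem~\ref{lattice} and Proposition~\ref{garside}. Let $U_P$, $U_{F_q}$ and $U_{D_q}$ be the preimages of $K(P)$, $K(F_q)$ and $K(D_q)$. The components of $U_{F_q}$ and $U_{D_q}$ are contractible by Lemma~\ref{cover}. Hence, for $k\ge1$,
\[H_k(U_P)\cong H_{k+1}(U,U_P)\cong\bigoplus_qH_{k+1}(U_{F_q},U_{D_q})=0 .\]
Each component of $U_P$ is a universal cover of $K(P)$. It is simply connected and acyclic, so it is contractible.
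\end{proof}

\section{The elliptic Artin groups.}

From now on $r=3$, so that $n=8$, $9$ or $10$. The polynomial $x_1^{p_1}+x_2^{p_2}+x_3^{p_3}$ has a simple elliptic singularity of type $\widetilde E_{n-2}$, with Milnor number $n$. We first compare $K(P)$ with its discriminant complement.

\subsection{The Lyashko--Looijenga map}

Following \cite{HR}, consider the polynomials
\[f_\lambda+\sum_{j=1}^{n-1}t_jm_j,\qquad (t,\lambda)\in M^{alg}=\C^{n-1}\times(\C-\{0,1\}).\]
Here $f_\lambda$ is the Legendre normal form of the singularity, and $m_1=1,m_2,\dots,m_{n-1}$ are monomials of smaller weighted degree. Near $(0,\lambda)$ this is a universal unfolding of $f_\lambda$. Let $M=\C^{n-1}\times\HH$ be the universal cover of $M^{alg}$, where $\HH$ is the upper half-plane.

Let $\Sigma\cong\C^n$ be the space of $n$-element multisets in $\C$. Let $\Sigma^\circ$ consist of those with $n$ distinct points and $\Sigma_0$ of those with only one. The \emph{Lyashko--Looijenga map} $L:M\to\Sigma$ sends a polynomial to its critical values, counted with multiplicity. The discriminant complement is
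\[Y=\{y\in M: 0\notin L(y)\}.\]
We use three theorems about $L$.

\begin{itemize}
\item[(L1)] Over $\Sigma^\circ$, the map $M^{alg}\to\Sigma$ is a finite covering. Hence $L$ is a covering over $\Sigma^\circ$. (\cite{Ja}; see \cite[Theorem 6.2]{HR}.)
\item[(L2)] Fix $v\in\Sigma^\circ$ and a distinguished system of paths for $v$. Taking vanishing cycles gives a bijection from $L^{-1}(v)$ to the set of distinguished bases of the Milnor lattice, modulo signs. (\cite[Theorem 7.1]{HR}.)
\item[(L3)] By adding fibres over $0$, $1$ and $\infty$, the space $M^{alg}$ extends to an orbibundle $M^{orb}\to\mathbb P^1$ on which $L$ is holomorphic. The added fibres are mapped into $\Sigma-\Sigma^\circ$. Over $\Sigma-\Sigma_0$ the map $M^{orb}\to\Sigma$ is a finite branched covering, and in particular is proper. (\cite[Theorem 6.3]{HR}.)
\end{itemize}

In (L3), a point of an added fibre has arbitrarily small neighbourhoods of the form $(B\times\Delta)/G$. Here $B$ is a ball and $\Delta$ is a disc with coordinate $\kappa$. The finite cyclic group $G$ acts linearly on $B$ and faithfully by rotations on $\Delta$, and the map to $\mathbb P^1$ is given by a power of $\kappa$.

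\begin{lemma}\label{bases}
The Milnor lattice can be identified with $K_0(\DD)$ so that distinguished bases modulo signs correspond bijectively to full exceptional sequences, compatibly with the braid group actions.
\end{lemma}

\begin{proof}
This is known, and can be seen as follows. Let $S_m$ be the $m\times m$ matrix with $1$ on the diagonal, $-1$ just above it and $0$ elsewhere. By Gabrielov's theorem \cite[\S2.6]{HR}, our singularity has a distinguished basis with Stokes matrix $S_{p_1-1}\otimes S_{p_2-1}\otimes S_{p_3-1}$. By \cite{KLM}, $\DD$ is the derived category of the tensor product of the path algebras of the linear quivers $A_{p_i-1}$. The simple modules, in lexicographic order, form a full exceptional sequence on which $\chi$ has the same matrix. Identify the two bases.

Up to signs, each braid action is generated by the moves $(\alpha,\beta)\mapsto(s_\alpha\beta,\alpha)$ on adjacent entries, where $s_\alpha$ is the reflection for the symmetrised form. The distinguished bases form one orbit, and so do the full exceptional sequences by (X4). Also by (X4), an exceptional sequence is determined by its classes up to sign.
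\end{proof}

Call $y\in Y$ \emph{general} if its $n$ critical values have distinct arguments. For such $y$ we define $f_y:\R\to P$. If no critical value has argument $2\pi\theta$, put $f_y(\theta)=1$. Otherwise start far out on the positive real axis, follow a large circle through the angle $2\pi\theta$, and go radially inwards to the critical value. The vanishing cycle of this path corresponds to an exceptional sheaf, and $f_y(\theta)$ is the subcategory which that sheaf generates.

After a small perturbation, any $n$ consecutive paths form a distinguished system. We measure angles in the direction which agrees with the order of such a system. Then $f_y$ satisfies (\ref{window}), so $f_y\in K(P)$.

\subsection{Two open covers}

\begin{definition}
An \emph{arc system} is a finite nonempty set of disjoint open arcs in $\R/\Z$, each of length less than $1/2$. If there are $d$ arcs, a \emph{labelling} $a$ assigns an element $a(J)\neq1$ of $P$ to each lift $J\subset\R$ of an arc, so that any $d$ consecutive labels have product $\gamma$. Write $a\le a'$ if each interval of $a$ lies in an interval of $a'$, and each label $a'(J')$ is the product of the labels $a(J)$ with $J\subseteq J'$. Let $\mathcal A$ be the resulting poset of labelled arc systems.
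\end{definition}

A labelling is determined by $d$ consecutive labels, and these may form any factorisation of $\gamma$ into nontrivial elements.

For $a\in\mathcal A$, let $U_a\subset K(P)$ be the set of functions $f$ which are supported in the intervals of $a$ and satisfy $\prod_{\theta\in J}f(\theta)=a(J)$ for each $J$. This set is open, since its preimage in each closed simplex is open. It is contractible: move each point of the support linearly to the midpoint of its interval.

Let $J_1<\dots<J_d$ be consecutive intervals of $a$, and let $C_j\subset\C-\{0\}$ be the open convex sector determined by $J_j$. Let $V_a\subset\Sigma$ be the open set of multisets with exactly $k_j=l(a(J_j))$ points in $C_j$ for each $j$.

\begin{lemma}\label{components}
There is a unique component $Y_a$ of $L^{-1}(V_a)$ whose general points are the general $y$ with $f_y\in U_a$. Every component of $L^{-1}(V_a)$ arises in this way from a unique labelling with the same arcs and the same numbers $k_j$.
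\end{lemma}

\begin{proof}
Put $V^\circ=V_a\cap\Sigma^\circ$. Removing a hypersurface from a connected complex manifold leaves it connected, so the components of $L^{-1}(V_a)$ correspond to those of $L^{-1}(V^\circ)$. By (L1) these correspond to the orbits of $\pi_1V^\circ$ on a fibre. We take the fibre over a multiset with distinct arguments. By (L2) and Lemma~\ref{bases}, applied to the paths above, it is the set of full exceptional sequences.

The space $V^\circ$ is a product of configuration spaces of the sectors. So $\pi_1V^\circ$ is the product of the braid groups on $k_1,\dots,k_d$ strands, and it acts by mutations inside consecutive blocks of these lengths. The exceptional sequences generating a given element of $P$ form one orbit. Therefore the orbits of $\pi_1V^\circ$ correspond to the factorisations $\gamma=x_1\cdots x_d$ with $l(x_j)=k_j$.

Finally, along a generic path in $L^{-1}(V^\circ)$ the values of $f_y$ change only by a mutation when two arguments cross. So the products over the $J_j$ are the same at all general points of a component.
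\end{proof}

\begin{lemma}\label{contractible}
Each $Y_a$ is contractible.
\end{lemma}

\begin{proof}
Choose points $c_j\in C_j$. Suppose first that $d=1$. For $0\le s\le1$, replace $t_1$ by $c_1+s(t_1-c_1)$, and for $j>1$ replace $t_j$ by $s^{w_j}t_j$. Here $w_j=1-\deg m_j>0$, with degrees normalised so that $\deg f_\lambda=1$. This moves each critical value $u$ to $c_1+s(u-c_1)$. So it retracts $L^{-1}(V_a)$ by deformation onto a copy of $\HH$.

Now let $d\ge2$, so that $V=V_a$ is disjoint from $\Sigma_0$. Let $\xi$ be the holomorphic vector field on $V$ whose flow at time $s\ge0$ sends each point $u\in C_j$ of a multiset to $c_j+e^{-s}(u-c_j)$. It is tangent to the hypersurface $Z=V-\Sigma^\circ$, and its flow contracts $V$ to a point $v_0\in V$. Let $N$ be the preimage of $V$ in $M^{orb}$.

We claim that $\xi$ lifts to $N$. Work in a smooth orbifold chart, and let $\phi$ be the map from the chart to $V$. By (L1) and (L3), $\phi$ has finite fibres and is unramified away from $\phi^{-1}(Z)$, so $\xi$ lifts there. At a general point of a component of $\phi^{-1}(Z)$ there are coordinates in which
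\[\phi(z)=(z_1^m,z_2,\dots,z_n)\]
and $Z$ is the first coordinate hyperplane. Since $\xi$ is tangent to $Z$, its lift is holomorphic at that point and tangent to $z_1=0$. By Hartogs' theorem the lift extends over the whole chart, and it is tangent to every component of $\phi^{-1}(Z)$. In particular it is tangent to the added fibres. The lifts are unique, so they agree on overlaps, and the claim follows.

Since $N\to V$ is proper, the lifted flow exists for all $s\ge0$. It preserves $N\cap M^{alg}$, so it lifts further to $L^{-1}(V)\subset M$.

Choose disjoint neighbourhoods $N_1,\dots,N_k$ in $N$ of the finitely many points over $v_0$. For a point of $M^{alg}$ take a ball, and for a point of an added fibre take a set $(B\times\Delta)/G$ as above. In the second case $N_i\cap M^{alg}$ is a bundle of balls over a punctured disc. It is aspherical, and its fundamental group $\Z$ injects into $\pi_1M^{alg}=\pi_1(\C-\{0,1\})$. So in both cases every component of the preimage of $N_i$ in $M$ is contractible.

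By properness, the flow eventually carries any compact subset of $Y_a$ into the preimage of $\bigcup N_i$. A map to $Y_a$ from a sphere of positive dimension is therefore homotopic to a map into a contractible subset of $Y_a$. Since $Y_a$ is a connected manifold, it is contractible.
\end{proof}

\begin{thm}\label{equivalence}
The discriminant complement $Y$ is homotopy equivalent to $K(P)$.
\end{thm}

\begin{proof}
We use the following nerve theorem \cite[Theorem A.3.1]{Lu}. Let $a\mapsto O_a$ be an order-preserving map from a poset to the open subsets of a space $O$. Suppose that for each point $o$, the poset $\{a:o\in O_a\}$ is weakly contractible. Then $O$ is weakly equivalent to the homotopy colimit of the $O_a$. If all the $O_a$ are contractible, this homotopy colimit is equivalent to the order complex of the poset.

If $a\le a'$ then $U_a\subseteq U_{a'}$. Also $Y_a\subseteq Y_{a'}$, because $Y_a$ is a connected subset of $L^{-1}(V_{a'})$ whose general points lie in $Y_{a'}$.

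Fix $y\in Y$. Say that an arc system is \emph{adapted} to $y$ if it covers the arguments of the critical values (divided by $2\pi$) and each arc contains at least one of them. By Lemma~\ref{components}, an adapted system has exactly one labelling $a$ with $y\in Y_a$. By uniqueness, these labellings are compatible with refinement. Any two adapted systems have a common adapted refinement. So $\{a:y\in Y_a\}$ is nonempty and directed downwards, and hence contractible. The same argument applies to $\{a:f\in U_a\}$ for $f\in K(P)$, using the support of $f$.

Thus $Y$ and $K(P)$ are both weakly equivalent to the order complex of $\mathcal A$. Both have the homotopy type of CW complexes.
\end{proof}

\subsection{Van der Lek's conjecture}

Let $R$ be the root system $E_\ell$, where $\ell=n-2$. Let $\mathfrak h$ be the complex Cartan subalgebra of the affine root system $R^{(1)}$, and let $\delta$ be the null root. Van der Lek's space $X_R$ is the quotient of
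\[\{z\in\mathfrak h:\operatorname{Im}\delta(z)>0,\ \alpha(z)\notin\Z\mbox{ for all real roots }\alpha\}\]
by the double affine Weyl group. The \emph{elliptic Artin group} is $A(R)=\pi_1X_R$. Let $M_R$ be the complement of the kernels of the roots in $\mathbb T\otimes\Z R$, where $\mathbb T$ is an elliptic curve.

We need two more known facts. First, $X_R$ is homotopy equivalent to the quotient of a principal circle bundle over $M_R$ by a free action of the finite Weyl group, and the fibre has infinite order in $A(R)$ \cite[\S1.4 and Remark 3.4]{IR}. Second, Looijenga \cite{Lo} identified the discriminant of a simple elliptic singularity with the discriminant of this reflection group. Precisely, the projection $Y\to\HH$ is isomorphic, over a small disc about any point, to the restriction of $\delta:X_R\to\HH$ to a disc.

\begin{thm}\label{main}
Let $R$ be $E_6$, $E_7$ or $E_8$. Then $K(P)$ is a K$(\pi,1)$ for $A(R)$ and is homotopy equivalent to $X_R$. The space $X_R$, the elliptic arrangement complement $M_R$, and the complement of the discriminant in the base of the semi-universal deformation of any singularity of type $\widetilde E_\ell$ are all aspherical.
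\end{thm}

\begin{proof}
The map $X_R\to\HH$ is a topological fibre bundle, since real linear isomorphisms between elliptic curves respect the arrangement. By Looijenga's theorem $Y\to\HH$ is a fibre bundle with the same fibre. So $X_R$, $Y$ and the part of $Y$ over any disc are homotopy equivalent. Weighted scaling of $t$ shows that the part over a small disc about $\lambda$ is homotopy equivalent to the local discriminant complement of $f_\lambda$. Now apply Theorems~\ref{aspherical} and~\ref{equivalence}. The statement about $M_R$ follows from the homotopy sequence of the circle bundle.
\end{proof}

\begin{corollary}
For $R=E_6$, $E_7$ or $E_8$, the group $A(R)$ has a presentation with one generator $\{E\}$ for each exceptional sheaf, and relations
\[\{E\}\{F\}=\{E'\}\{F'\}\]
whenever $(E,F)$ and $(E',F')$ are exceptional pairs generating the same subcategory. It is torsion-free, has cohomological dimension $\ell+1$ and has infinite cyclic centre.
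\end{corollary}

\begin{proof}
We have $A(R)\cong\Gamma(P)$. Every element of $P$ is a product of elements of length one, and any two such factorisations are related by mutations. This gives the presentation. The group is torsion-free because $K(P)$ is aspherical and finite-dimensional.

By Theorem~\ref{main}, $A(R)$ has a subgroup $A_0$ of finite index which is a central extension of $\pi_1M_R$ by $\Z$. The aspherical variety $M_R$ is the complement of an ample divisor, so it is affine of dimension $\ell$. The holomorphic volume form gives a nonzero class in $H^\ell(M_R;\C)$. Hence $\pi_1M_R$ has cohomological dimension $\ell$ and $A_0$ has cohomological dimension $\ell+1$. By Serre's theorem, so does $A(R)$.

The intersections of positive dimension in the arrangement are unions of tori. So, by inclusion--exclusion, the Euler characteristic of $M_R$ is the sum of the M\"obius numbers of the zero-dimensional ones. These are nonzero and all have the same sign. By Gottlieb's theorem \cite{Go}, $\pi_1M_R$ has trivial centre, so the centre of $A_0$ is infinite cyclic. The centre of $A(R)$ is nontrivial, because $\partial^2$ is induced by $\tau^{-1}$, which has finite order, so that a power of $\{\gamma\}$ is central. It is torsion-free and virtually cyclic, and hence infinite cyclic.
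\end{proof}

\end{document}
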